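\documentclass{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\D}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\F}{\mathrm F}

\title{Near-optimal couplings of arbitrary real L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to logarithmic factors, how closely the paths of two arbitrary real L\'evy processes can be coupled. The answer is an inequality between their L\'evy--Khintchine exponents, evaluated at joint characters of the position and the jumps. Up to logarithmic factors in $r$ and $\ve$, it is necessary and sufficient for a coupling whose uniform error exceeds $r$ with probability at most $\ve$. No moments, regularity or scaling limit are assumed. We deduce the exact exponent of almost sure approximation in both small and large time, two-sided bounds on the Prokhorov distance, and analogous results for arbitrary pairs of random walks.
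\end{abstract}

\maketitle

\section{Introduction}

L\'evy processes are routinely replaced by one another: a model by its scaling limit, a process of infinite activity by one that can be simulated, a true law by an estimated one. The resulting error is controlled by a coupling that keeps the two paths close. When one process is a Brownian motion, the attainable accuracy has been understood since the work of Koml\'os, Major and Tusn\'ady~\cite{KMT} and Sakhanenko~\cite{Sak84}. Gonz\'alez C\'azares, Kramer-Bang and Mijatovi\'c~\cite{GKM} introduced two couplings for general pairs. They showed that these often attain the optimal Wasserstein rate when one process is stable and the other satisfies a second-order condition. For a general pair it has remained unclear which features of the generating triplets determine the distance between the paths. This is in contrast with the Hellinger distance, for which there is a closed formula~\cite{New}.

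The purpose of this paper is to settle the question for all real-valued L\'evy processes, up to logarithmic factors. The processes may have arbitrarily heavy tails and arbitrarily singular L\'evy measures, and neither needs to be close to a Gaussian or stable law. We show that there is only one obstruction to a good coupling: a difference between the expectations of a character
\[
\exp\Big(i\theta X_t+i\sum_{s\le t}f(\Delta X_s)\Big)
\]
under the two laws. These expectations are explicit. The characters with $f=0$ compare the marginals, and those with $\theta=0$ compare the jumps. We prove that these two families suffice when one of the L\'evy measures is unimodal, and that they do not suffice in general.

\subsection{Summary of our results}
Table~\ref{tab} lists the main conclusions. In it, $\F(T,r,\ve)$ denotes the Fourier inequality~\eqref{eq:F} below, which involves only the two triplets.

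\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}\hline
Quantity & Criterion & Loss\\ \hline
error $r$ on $[0,T]$ with failure probability $\ve$ & $\F(T,r,\ve)$ & logarithmic\\ \hline
Prokhorov distance on $[0,1]$ & least $r$ with $\F(1,r,r)$ & logarithmic\\ \hline
best $a$ in $|X_t-Y_t|=O(t^a)$ a.s., $t\to\infty$ & $\F(T,T^a,1)$ for large $T$ & none\\ \hline
best $a$ in $|X_t-Y_t|=O(t^a)$ a.s., $t\downarrow0$ & $\F(T,T^a,1)$ for small $T$ & none\\ \hline
\end{tabular}
\caption{Theorem~\ref{thm:main} and Corollary~\ref{cor:rates}, for arbitrary real $X$ and $Y$.}
\label{tab}
\end{table}

\subsection{A heuristic account of the coupling}
Interpolate linearly between the two exponents. To first order, this moves a jump of size $x$ with a bounded velocity $u(x)$. The path then moves with velocity $\sum_{s\le t}u(\Delta X_s)$ plus a drift, and this sum fluctuates like a random walk. However, adding a divergence-free field to the velocity does not change the evolution of the law. If two fields $V,V'$ act on independent sets of jumps and have divergences $D,D'$, then $D'V-DV'$ is divergence-free. We add corrections of this form on every dyadic time interval, so as to cancel the displacement accumulated there.

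The Hahn--Banach theorem shows that corrections of the right size exist unless some character violates the Fourier inequality. The argument differentiates in the jump sizes, so it needs jumps with a density. We create these by local rearrangements of the L\'evy measures, whose cost is logarithmic by Sakhanenko's theorem.

\subsection{Comparison with the literature}
Under the couplings of~\cite{GKM}, the pair $(X,Y)$ is itself a L\'evy process. Optimal Markovian couplings were studied in~\cite{KMM}. For the quadratic cost, they have been identified in every dimension~\cite{KL} and shown to be optimal among immersion couplings~\cite{LO}. If $(X,Y)$ is a L\'evy process, then $X-Y$ is either deterministic or spreads at least like $\sqrt t$ as $t\to\infty$. Unrestricted couplings, which are our subject, can be far better.

For marginals, Mariucci and Rei{\ss}~\cite{MR} proved general upper bounds and the Toscani--Fourier lower bound that is also used in~\cite{GKM}. Our lower bound extends the latter to characters of the jumps. Autran~\cite{Aut} expands the Wasserstein distance between marginals with a Gaussian component under perturbations of the triplet. As in our Lemma~\ref{lem:flux}, his perturbations consist of a flux and a change of mass.

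Strong approximation has been developed for particular limits, mainly Gaussian~\cite{Bor,KMT,Sak84,Zai} and stable~\cite{BD,CDH}. For a Gaussian limit the classical results have better logarithmic factors than ours, and Sakhanenko's theorem is an input to our proof. We know of no earlier matching bounds for general pairs. Several other tools we use are classical: interpolation of exponents~\cite{HPS}, integration by parts in the jump sizes~\cite{Bis}, Hamilton--Jacobi duality~\cite{BGL} and the dyadic decomposition of time~\cite{KMT}.

\subsection{Organisation of the article}
Section~\ref{sec:main} states the results and gives examples. Section~\ref{sec:local} constructs the local couplings. The upper and lower bounds are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Section~\ref{sec:proofs} deduces the results of Section~\ref{sec:main}, and Section~\ref{sec:concl} describes what remains open.

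\section{Assumptions and main results}\label{sec:main}

Let $X$ and $Y$ be real L\'evy processes with generating triplets $(\gamma_X,\sigma_X^2,\nu_X)$ and $(\gamma_Y,\sigma_Y^2,\nu_Y)$ for the cutoff $\1_{[-1,1]}$, and put $\nu=\nu_X+\nu_Y$. We study
\[
\Pi_T(X,Y;r)=\inf\p\Big(\sup_{t\le T}|X_t-Y_t|>r\Big),\qquad T,r>0,
\]
where the infimum is over all couplings of the two processes.

Let $\mathcal F_r$ be the set of Lipschitz functions $f:\R\to\R$ that vanish on $[-r,r]$. For $\theta\in\R$ and $f\in\mathcal F_r$, define
\[
\psi_X(\theta,f)=i\gamma_X\theta-\frac{\sigma_X^2\theta^2}{2}+\int\big(e^{i(\theta x+f(x))}-1-i\theta x\1_{\{|x|\le1\}}\big)\nu_X(\mathrm dx).
\]
Then $\E\exp(i\theta X_t+i\sum_{s\le t}f(\Delta X_s))=e^{t\psi_X(\theta,f)}$. Set
\[
\Psi_T(\theta,f)=T|\psi_X(\theta,f)-\psi_Y(\theta,f)|,\qquad
Q_T(\theta,f)=1+T\big|\Re\big(\psi_X(\theta,f)+\psi_Y(\theta,f)\big)\big|.
\]
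The rate at which jumps can be matched across the level $z$, with displacement at most $r$, is bounded by
\[
\kappa_r(z)=\min\{\nu_X(z-r,z),\nu_Y(z,z+r)\}+\min\{\nu_Y(z-r,z),\nu_X(z,z+r)\}.
\]

\begin{assumption}[$\F(T,r,\ve)$]
For all $|\theta|\le1/r$ and $f\in\mathcal F_r$,
\begin{equation}\label{eq:F}
\Psi_T(\theta,f)\le r|\theta|\,Q_T(\theta,f)+2T\int|f'(z)|\kappa_r(z)\D z+\ve\sqrt{Q_T(\theta,f)}.
\end{equation}
\end{assumption}

The three terms on the right correspond to moving the path by $r$, moving the jumps by $r$, and discarding an event of probability $\ve$. The assumption weakens as $r$ or $\ve$ increases. Since $hQ_T\le Q_{hT}$, we also have
\begin{equation}\label{eq:horizon}
\F(T,r,\ve)\implies\F(hT,r,\sqrt h\,\ve),\qquad h\in(0,1].
\end{equation}

\subsection{General pairs}
Our bounds depend logarithmically on the activity at resolution $r$, through
\[
N_T(r)=T\Big(\frac{\sigma_X^2+\sigma_Y^2}{r^2}+\int\Big(1\wedge\frac{x^2}{r^2}\Big)\nu(\mathrm dx)\Big),\qquad
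\Lambda=2+\log\frac{1+N_T(r)}{\ve}.
\]

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold for all real L\'evy processes $X,Y$, all $T,r>0$ and all $\ve\in(0,1]$.

\noindent{\normalfont(a)} If $\F(T,r,\ve)$ holds, then $\Pi_T(X,Y;C\Lambda^9r)\le C\Lambda^9\ve$.

\noindent{\normalfont(b)} If $\F(T,r,\ve)$ fails, then $\Pi_T(X,Y;cr)\ge c\ve/\sqrt{\log(e/\ve)}$.
\end{theorem}

\begin{remark}\label{rem:log}
Some logarithmic loss in (a) is unavoidable. A compensated unit-rate Poisson process and a standard Brownian motion satisfy $\F(T,1,0)$ for every $T$, by Taylor's formula. By the Erd\H os--R\'enyi law~\cite{ER}, every coupling of them has error at least of order $\log T$ with probability tending to one.
\end{remark}

The Prokhorov distance for the uniform norm is $\pi(X,Y)=\inf\{r>0:\Pi_1(X,Y;r)\le r\}$. Call $a>0$ \emph{attainable at $\infty$} (resp.\ \emph{at $0$}) if some coupling satisfies $|X_t-Y_t|=O(t^a)$ almost surely as $t\to\infty$ (resp.\ $t\downarrow0$).

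\begin{corollary}\label{cor:rates}
Let $X,Y$ be arbitrary real L\'evy processes.

\noindent{\normalfont(a)} The optimal exponents of almost sure approximation are
\begin{align*}
\inf\{a:a\text{ is attainable at }\infty\}&=\inf\{a>0:\F(T,T^a,1)\text{ holds for all large }T\},\\
\sup\{a:a\text{ is attainable at }0\}&=\sup\{a>0:\F(T,T^a,1)\text{ holds for all small }T\}.
\end{align*}

\noindent{\normalfont(b)} Let $r_*=\inf\{r\in(0,1]:\F(1,r,r)\text{ holds}\}$, with $r_*=1$ if this set is empty. Then, with both bounds read as $0$ if $r_*=0$,
\[
\frac{c\,r_*}{\sqrt{\log(e/r_*)}}\le\pi(X,Y)\le Cr_*\log^9\frac{e(1+N_1(1))}{r_*}.
\]
\end{corollary}

\subsection{Random walks}
Let $\nu_X,\nu_Y$ now be probability measures on $\R$, and let $X,Y$ be the random walks with these step distributions. Put $\psi_X(\theta,f)=\int(e^{i(\theta x+f(x))}-1)\nu_X(\mathrm dx)$. In Assumption $\F$, let $f$ range over \emph{all} Lipschitz functions.

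\begin{corollary}\label{cor:walks}
With these conventions and $N_T(r)=T$, Theorem~\ref{thm:main} holds for arbitrary real random walks, for all integers $T$ larger than an absolute constant and all $\ve\in[1/T,1]$. The first identity in Corollary~\ref{cor:rates}(a) also holds.
\end{corollary}

\subsection{Unimodal L\'evy measures}
Call a L\'evy measure \emph{unimodal} if it has a density that is non-increasing in $|x|$ on each half-line. This covers Brownian motion and all stable, exponentially tempered stable and self-decomposable processes.

\begin{theorem}\label{thm:unimodal}
Let $\nu_Y$ be unimodal and $X$ arbitrary. Then Theorem~\ref{thm:main}(a) and Corollary~\ref{cor:rates} remain true if~\eqref{eq:F} is required only in the two cases $f=0$ and $\theta=0$.
\end{theorem}

For such $Y$, the distance between the paths is therefore governed by a Toscani--Fourier comparison of the marginals and a comparison of the L\'evy measures.

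\begin{example}[Small-time stable domain of attraction]
Let $\alpha/2<\beta<\alpha<2$. Let $Y$ and $X$ be symmetric pure-jump processes with L\'evy densities $|x|^{-1-\alpha}$ and $|x|^{-1-\alpha}+|x|^{-1-\beta}$, respectively. The optimal exponent at $0$ is
\[
a_*=\frac{1+\alpha-\beta}{2\beta-\alpha}.
\]
By comparison, the comonotonic coupling of~\cite{GKM} displaces jumps of the typical size $t^{1/\alpha}$ by an amount of the larger order $t^{(1+\alpha-\beta)/\alpha}$.

To see this, take $\ve=1$, $x_0=C_1T^{1/(2\beta-\alpha)}$ and $r=C_2x_0^{1+\alpha-\beta}$, with $C_1,C_2$ large and $T$ small. For $|\theta|\ge1$ we have $\Psi_T(\theta,0)\asymp T|\theta|^\beta$ and $Q_T(\theta,0)\asymp1+T|\theta|^\alpha$. Hence $\Psi_T(\theta,0)$ is at most $\sqrt{Q_T}$ for $|\theta|\le1/x_0$, and at most $r|\theta|Q_T$ otherwise. For $\theta=0$, the jumps with $|x|>x_0$ contribute at most $\sqrt{Q_T}$ to $\Psi_T$, by the Cauchy--Schwarz inequality. The others contribute at most $T\int_{|z|\le x_0}|f'||z|^{-\beta}\D z/\beta\le T\int|f'|\kappa_r$, because $\kappa_r(z)\ge r|2z|^{-1-\alpha}$ for $|z|>r$. Conversely, if $r=T^a$ with $a>a_*$, then~\eqref{eq:F} fails for small $T$ at $f=0$ and $\theta=T^{-b}$, where $1/(2\beta-\alpha)<b<a/(1+\alpha-\beta)$.
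\end{example}

\begin{example}[Marginals and jumps do not suffice in general]
Let $W$ be a continuous-time simple random walk, $P$ its unit-rate jump counter and $B$ an independent Brownian motion. For $M\ge10$ set $X=MW+B$ and $Y_t=MW_t+P_t-t$. Then
\[
\psi_Y(\theta,0)-\psi_X(\theta,0)=(e^{i\theta}-1)(\cos M\theta-1)+\big(e^{i\theta}-1-i\theta+\theta^2/2\big),
\]
which is at most $|\theta||\Re\psi_X(\theta,0)|$ in modulus. Moreover, the jumps of $Y$ are those of $X$ shifted by $1$. So~\eqref{eq:F} holds with $r=1$ and $\ve=0$, for every $T$, whenever $f=0$ or $\theta=0$.

Now take any coupling. On the event $\sup_{t\le T}|X_t-Y_t|\le r<M/4$, the jumps of $X$ and $Y$ agree in time and sign. The Brownian part of $X$ at time $T$ is then within $r$ of a function of the jumps of $X$, of which it is independent. Hence $\Pi_T(X,Y;r)\ge1-r/\sqrt T$. For $M=\sqrt T$, the optimal error is of order $\sqrt T$.
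\end{example}

\section{Local couplings}\label{sec:local}

Replacing $X$ by $(X_{Tt}/r)_{t\ge0}$, and likewise $Y$, reduces Theorems~\ref{thm:main} and~\ref{thm:unimodal} to the case $T=r=1$. We assume this in Sections~\ref{sec:local}--\ref{sec:lower}, drop the subscript $T$, and write $N=N_1(1)$. Constants $C$ may change from line to line. Sums of processes are sums of independent copies, and $X^{(h)}=(X_{ht})_{t\ge0}$.

Write $U\sim_aU'$ if $\Pi_1(U,U';a)\le a\ve$. By gluing couplings, $U\sim_aU'\sim_bU''$ implies $U\sim_{a+b}U''$. Similarly, $U\sim_aU'$ and $W\sim_bW'$ imply $U+W\sim_{a+b}U'+W'$.

We use the following theorem of Sakhanenko~\cite{Sak84} (see also~\cite{Zai}). Let $\xi_1,\dots,\xi_k$ be independent and centred, with $\lambda\E[|\xi_i|^3e^{\lambda|\xi_i|}]\le\E\xi_i^2$ for some $\lambda>0$. Then they can be coupled with independent centred Gaussian variables $\zeta_i$ of the same variances so that, for an absolute $c>0$,
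\begin{equation}\label{eq:sak}
\E\exp\Big(c\lambda\max_{j\le k}\Big|\sum_{i\le j}(\xi_i-\zeta_i)\Big|\Big)\le1+\lambda\Big(\sum_{i\le k}\E\xi_i^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:local}
We have $U\sim_aU'$ with $a=C(1+\log((1+v)/\ve))$ in each of the following cases.

\noindent{\normalfont(a)} $U,U'$ are centred L\'evy processes with jumps bounded by $3$ and variance $v$ at time $1$.

\noindent{\normalfont(b)} $U,U'$ are compound Poisson with L\'evy measures $\sum_j\lambda_j$ and $\sum_j\lambda_j'$ of mass $v$. For each $j$, the measures $\lambda_j,\lambda_j'$ have equal mass, mean and variance, and are supported in a common interval of length $4$.
\end{lemma}

\begin{proof}
(a) Split $[0,1]$ into $\lceil1+v\rceil$ equal intervals. An increment $\xi$ has variance $w\le1$ and satisfies $\E e^{\pm\xi}\le e^{Cw}$. Hence $\E[|\xi|^3e^{|\xi|/2}]\le C\E[\cosh\xi-1]\le Cw$, and~\eqref{eq:sak} applies with an absolute $\lambda$. Couple the increments of both processes with the same Gaussian variables. By Doob's inequality, the oscillation over one interval exceeds $x$ with probability at most $Ce^{-x/2}$. Markov's inequality and a union bound give the claim.

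(b) Give $U$ and $U'$ the same jump times and the same labels $j$. Conditionally on these, the centred jumps are independent and bounded by $4$, and corresponding jumps have equal means and variances. Apply~\eqref{eq:sak} to both sequences and average over the number of jumps.
\end{proof}

Put $\bar\kappa_r(z)=\min\{\nu(z-r,z),\nu(z,z+r)\}\ge\kappa_r(z)$. Choose $\rho\ge3$ with $\nu(|x|>\rho)\le\ve$, and set
\[
S=[-\rho,\rho],\qquad v_X=\sigma_X^2+\int_{|x|\le1}x^2\nu_X(\mathrm dx),\qquad m=\sigma_X^2+\sigma_Y^2+\int_{|x|\le3}x^2\nu(\mathrm dx).
\]
Define the following finite measures on $S$:
\begin{align*}
\hat\nu_X(\mathrm dx)&=\tfrac32v_X\1_{\{|x|\le1\}}\D x+\1_{\{1<|x|\le\rho\}}\nu_X(\mathrm dx),\\
\mu(\mathrm dx)&=m\1_{\{|x|\le2\}}\D x+\1_{\{1<|x|\le\rho\}}\nu(\mathrm dx)+\1_{\{2<|x|\le\rho\}}\bar\kappa_1(x)\D x.
\end{align*}
Let $\hat X$ be the compound Poisson process with L\'evy measure $\hat\nu_X$, plus the drift $\gamma_Xt$. Define $\hat\nu_Y$ and $\hat Y$ in the same way. Note that $\hat\nu_X+\hat\nu_Y\le\frac32\mu$ and $\mu(S)\le CN$.

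\begin{lemma}\label{lem:fill}
We have $X\sim_{C\Lambda}\hat X$ and $Y\sim_{C\Lambda}\hat Y$. If $k\ge1$ and $R$ is compound Poisson with L\'evy measure $k\mu$, then $(X+Y)^{(25k)}\sim_{C(\Lambda+\log k)}R+R'$ for some L\'evy process $R'$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:local}(a) and the choice of $\rho$. For the second, we produce the three terms of $k\mu$ separately and collect all unused summands in $R'$.

The first term has variance $16km/3$. The process $(X+Y)^{(6k)}$ has an independent centred summand with this variance and jumps bounded by $3$, so Lemma~\ref{lem:local}(a) applies. The second term is part of the L\'evy measure of $(X+Y)^{(k)}$.

For the third, take an integer $j\ge2$ or $j\le-3$, and let $\lambda_j$ be the restriction of $\nu$ to $(j-1,j+2)$. Let $\xi,\xi'$ have the normalised law $\lambda_j$, let $\vartheta$ be uniform on $[0,1]$, and take all three independent. Let $\lambda_j'$ have the same mass as $\lambda_j$ and be the equal mixture of the laws of
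\[
\xi+\vartheta(\xi'-\xi)\qquad\text{and}\qquad\E\xi+\sqrt{4/3}\,(\xi-\E\xi).
\]
Both variables have mean $\E\xi$, and their variances are $2/3$ and $4/3$ times that of $\xi$. Hence $\lambda_j,\lambda'_j$ satisfy the conditions of Lemma~\ref{lem:local}(b). For a.e.\ $z$, the absolutely continuous part of the law of the first variable has density at least
\[
\tfrac23\p(\xi<z)\p(\xi>z)\ge\tfrac13\min\{\p(\xi<z),\p(\xi>z)\}.
\]
Therefore $6\lambda_j'\ge\bar\kappa_1(z)\D z$ on $[j,j+1]$. Since $6k\sum_j\lambda_j\le18k\nu$, we may apply Lemma~\ref{lem:local}(b) to a summand of $(X+Y)^{(18k)}$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

We prove the upper bound under a slightly weaker assumption. For $y\ge1$, put $\omega_0(y)=\ve\sqrt y$, and $\omega_\theta(y)=|\theta|y+\ve^2/|\theta|$ for $\theta\ne0$. Then $\omega_\theta(y)\ge\max\{\ve\sqrt y,|\theta|y\}$ and $\omega_\theta(Cy)\le C\omega_\theta(y)$ for $C\ge1$. For $|\theta|\le1$, $x\ge0$ and $h\in(0,1]$, we also have $\omega_\theta(y+x)\le\omega_\theta(y)+x$ and $h\,\omega_\theta(1+x)\le\omega_\theta(1+hx)$.

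\begin{assumption}[W]
There is $A\ge1$ such that, for all $|\theta|\le1$ and $f\in\mathcal F_1$,
\[
\Psi(\theta,f)\le A\Big(\omega_\theta(Q(\theta,f))+\int|f'|\bar\kappa_1\D z\Big).
\]
\end{assumption}

\begin{theorem}\label{thm:upper}
Under Assumption (W) we have $X\sim_{C\Lambda^9}Y$, where $C$ depends only on $A$.
\end{theorem}

Assumption (W) is in force throughout this section, and constants may depend on $A$. Let $\mathcal C$ be the space of real $C^1$ functions on $S$ that vanish at $0$. Write $|\cdot|_s$ for the norm of $L^s(\mu)$, and set
\[
q(h)=\int(h^2\wedge1)\D\mu,\qquad\eta=\hat\nu_Y-\hat\nu_X,\qquad b=\gamma_Y-\gamma_X.
\]

We use the Hahn--Banach theorem in the following form. Let $\mathcal K$ be a convex set of linear functionals on a real vector space, compact for pointwise convergence. A linear functional $L$ belongs to $\mathcal K$ if and only if $L\le\sup_{k\in\mathcal K}k$ pointwise. Below, $\mathcal K$ is always a linear image of a product of weak-$*$ compact balls.

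\subsection{The velocity of the jumps}

\begin{lemma}\label{lem:flux}
There are functions $u,\alpha$ and a signed measure $\eta_1$ on $S$, with $|u|_\infty\le C$ and $|\alpha|_2+|\eta_1|(S)\le C\ve$, such that
\begin{equation}\label{eq:flux}
\int\phi\D\eta=\int\phi'u\D\mu+\int\phi\alpha\D\mu+\int\phi\D\eta_1,\qquad\phi\in\mathcal C.
\end{equation}
Moreover, put $\bar b=b+\int u\D\mu$ and $\mathcal R(h,\theta)=1+q(h)+|h'-\theta|_1/\theta+\ve^2/\theta^2$. Then, for $h\in\mathcal C$,
\begin{equation}\label{eq:R}
\Big|\int u\sin h\D\mu\Big|\le C\mathcal R(h,\theta)\quad\text{for all }\theta>0,\qquad
|\bar b|\le C\mathcal R(h,\theta)\quad\text{for }\theta\in(0,1].
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for $|\theta|\le1$ and $h\in\mathcal C$,
\begin{equation}\label{eq:H}
\Big|i\theta b+\int(e^{ih}-1)\D\eta\Big|\le C\big(\omega_\theta(1+q(h))+d\big),\qquad d=|h'-\theta|_1.
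\end{equation}
Let $f_0(x)=h(x)-\theta x$ on $S$, extended continuously by constants, and put $f(x)=f_0(x)\min\{(|x|-1)_+,1\}$. Then $f\in\mathcal F_1$, and $w=\sup_{[-2,2]}|f_0|$ satisfies $mw\le d$. Since $\bar\kappa_1\le m$ on $\{1<|z|\le2\}$, we obtain $\int|f'|\bar\kappa_1\le Cd$. Integrating the inequality $\theta^2x^2\le2(h(x)^2\wedge1)+2w$ over $[-1,1]$ gives $m\theta^2\le C(q(h)+d)$. By Taylor's formula,
\[
\Big|\psi_X(\theta,f)-i\theta\gamma_X-\int(e^{ih}-1)\D\hat\nu_X\Big|\le C(m|\theta|^3+mw+\ve)\le C(|\theta|q(h)+d+\ve),
\]
and likewise for $Y$. Taking real parts gives $Q(\theta,f)\le C(1+q(h)+d)$. Assumption (W) now yields~\eqref{eq:H}.

Take the imaginary part of~\eqref{eq:H} with $\theta=0$ and $h=\arcsin\phi$, where $\sup|\phi|=1/2$. By homogeneity,
\[
\Big|\int\phi\D\eta\Big|\le C\big(|\phi'|_1+\ve|\phi|_2+\ve\sup|\phi|\big),\qquad\phi\in\mathcal C.
\]
The Hahn--Banach theorem gives~\eqref{eq:flux}.

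Apply~\eqref{eq:flux} to $\phi=1-\cos h$ and to $\phi=\sin h$. The last two terms are at most $C\ve(1+\sqrt{q(h)})\le C\theta\mathcal R$, and replacing $h'$ by $\theta$ in the first term costs at most $Cd\le C\theta\mathcal R$. Since $\int|u|(1-\cos h)\D\mu\le Cq(h)$, we get
\[
\int(1-\cos h)\D\eta=\theta\int u\sin h\D\mu+O(\theta\mathcal R),\qquad
\theta b+\int\sin h\D\eta=\theta\bar b+O(\theta\mathcal R).
\]
For $\theta\le1$, both left-hand sides are $O(\theta\mathcal R)$ by~\eqref{eq:H}. For $\theta>1$, the first is at most $Cq(h)\le C\theta\mathcal R$ in modulus, because $|\eta|\le\frac32\mu$.
\end{proof}

\subsection{Decomposition of the velocity at each time scale}
Let $n\ge0$ be the least integer with $2^n\ge\mu(S)$, and put $p=n+\Lambda\le C\Lambda$. For $0\le j\le n$, let $\mathcal I_j$ be the partition of $(0,1]$ into left-open intervals of length $\ell_j=2^{j-n}$. We write $\|\cdot\|_p$ for the norm of $L^p(\p)$ and $V^*=\sup_{t\le1}|V_t|$ for a path $V$.

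Let $\wt\Xi$ be a compensated Poisson measure with intensity $\mathrm dt\otimes\mu$, and let $I\in\mathcal I_j$. The inequalities of Bernstein and Doob give an absolute $C_0\ge1$ such that
\begin{equation}\label{eq:bern}
\Big\|\sup_t\Big|\int_{(I\cap[0,t])\times S}a\D\wt\Xi\Big|\Big\|_p\le C_0\big(\sqrt{p\ell_j}\,|a|_2+p|a|_\infty\big).
\end{equation}
Fix $K=16C_0^2p\le C\Lambda$. Define
\[
|a|_{(j)}=\max\{|a|_\infty,\sqrt{\ell_j}\,|a|_2\},\qquad|\phi|'_{(j)}=\sup\Big\{\ell_j\int a\phi\D\mu:|a|_{(j)}\le1\Big\}.
\]
Testing with $a=(\phi\wedge1)\vee(-1)$ shows that
\begin{equation}\label{eq:dual}
|\phi|'_{(j)}\le1\implies\ell_j\int(\phi^2\wedge|\phi|)\D\mu\le1.
\end{equation}

For $e,a\in L^\infty(\mu)$, write $a=\partial^*e$ if $\int\phi'e\D\mu=\int\phi a\D\mu$ for all $\phi\in\mathcal C$. Call $c\in L^\infty(\mu)$ an \emph{$s$-shift at level $j$} if $\partial^*c$ exists and
\[
\ell_j\int c\D\mu=1,\qquad|c|_\infty\le1/K,\qquad|\partial^*c|_{(j)}\le1/s.
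\]
Let $s_j$ be the supremum of those $s>0$ for which an $s$-shift at level $j$ exists, with $s_j=0$ if there is none. Informally, $s_j$ is the scale on which the increment over a time $\ell_j$ can be translated by small moves of the jumps.

\begin{lemma}\label{lem:shift}
{\normalfont(a)} We have $s_0=0$, $s_j<\infty$ and $s_{j+1}\ge\sqrt2\,s_j$.

\noindent{\normalfont(b)} If $s_j>0$, there is a non-negative $(s_j/2)$-shift at level $j$.

\noindent{\normalfont(c)} If $\partial^*e$ exists, then $\ell_j|e|_1\le K|e|_\infty+s_j|\partial^*e|_{(j)}$.

\noindent{\normalfont(d)} If $s>s_j$, there is $g\in\mathcal C$ with $|g|'_{(j)}\le s$ and $\ell_j|g'-1|_1\le K$.
\end{lemma}

\begin{proof}
(a) The first claim holds because $\ell_0\mu(S)<K$. Testing $\partial^*c$ against $\phi(x)=x$ gives $s_j\le|\phi|'_{(j)}<\infty$. If $c$ is an $s$-shift at level $j$, then $c/2$ is a $\sqrt2s$-shift at level $j+1$.

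(b), (c) Let $a=\partial^*e$. By Fubini's theorem, $e\mu=G(z)\D z$, where $G(z)=\int_{(z,\rho]}a\D\mu$ for $z>0$ and $G(z)=-\int_{[-\rho,z)}a\D\mu$ for $z<0$. On each half-line, the increments of $|G|$ are dominated by the measure $|a|\mu$. So $|G|$ has the same form as $G$, with $a$ replaced by some $a_1$ satisfying $|a_1|\le|a|$. As $|e|\mu=|G|\D z$, it follows that $\partial^*|e|$ exists and $|\partial^*|e||\le|\partial^*e|$.

To obtain (b), replace a shift $c$ by $|c|/(\ell_j|c|_1)$, noting that $\ell_j|c|_1\ge1$. For (c), suppose that $M=\ell_j|e|_1>K|e|_\infty$. Then $|e|/M$ is an $s$-shift with $s=M/|\partial^*e|_{(j)}$, and so $M\le s_j|\partial^*e|_{(j)}$.

(d) On $\mathcal C\times\R$, consider the functionals
\[
(g,\theta)\mapsto\ell_j\int c(\theta-g')\D\mu+\ell_j\int ag\D\mu,\qquad|c|_\infty\le1/K,\quad|a|_{(j)}\le1/s.
\]
Such a functional equals $(g,\theta)\mapsto\theta$ only if $c$ is an $s$-shift with $\partial^*c=a$. There is no $s$-shift, so the Hahn--Banach theorem gives $(g,\theta)$ with $\theta>\ell_j|g'-\theta|_1/K+|g|'_{(j)}/s$. Divide by $\theta$.
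\end{proof}

Let $J$ be the largest $j\le n$ with $\ve\sqrt{\ell_j}\,s_j\le1$. The next proposition is where the characters with both $\theta\ne0$ and $f\ne0$ are used.

\begin{proposition}\label{prop:dec}
For each $j\le J$ we have $\ell_j|\bar b|\le C\Lambda$, and $u=a_j+\partial^*e_j$ for functions satisfying
\[
|a_j|_{(j)}\le C\Lambda,\qquad\ell_j\Big|\int e_j\D\mu\Big|\le C\Lambda s_j,\qquad|e_j|_{(j)}\le C\Lambda^{5/2}s_j.
\]
\end{proposition}

\begin{proof}
Write $\ell=\ell_j$. Take $s>s_j$ with $\ve\sqrt\ell\,s\le2$, and let $g$ be as in Lemma~\ref{lem:shift}(d). For $\bar s=s\vee1$, \eqref{eq:dual} gives $\ell\mathcal R(g/\bar s,1/\bar s)\le CK$. The bound on $\bar b$ follows from~\eqref{eq:R}.

Let $(\phi,\theta)\in\mathcal C\times\R$ satisfy $|\phi|'_{(j)}+s|\theta|+s\ell|\phi'-\theta|_1\le1$. Put
\[
h_0=3g/s,\quad\theta_0=3/s,\qquad h_1=h_0+\phi,\quad\theta_1=\theta_0+\theta\ge2/s.
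\]
By~\eqref{eq:dual}, $\ell\mathcal R(h_i,\theta_i)\le CK$ for $i=0,1$. Moreover,
\[
|\sin h_1-\sin h_0-\phi|\le C\big((h_0^2\wedge1)+(\phi^2\wedge|\phi|)\big).
\]
Thus~\eqref{eq:R}, \eqref{eq:dual} and $|u|_\infty\le C$ imply $\ell|\int u\phi\D\mu|\le CK$. Using homogeneity and letting $s\downarrow s_j$, we obtain, for all $(\phi,\theta)$,
\[
\ell\int u\phi\D\mu\le CK\big(|\phi|'_{(j)}+s_j|\theta|+s_j\ell|\phi'-\theta|_1\big).
\]
By the Hahn--Banach theorem,
\[
\ell\int u\phi\D\mu=\ell\int a_j\phi\D\mu+\zeta\theta+\ell\int e_j(\phi'-\theta)\D\mu
\]
for some $a_j,\zeta,e_j$ with $|a_j|_{(j)}\le CK$, $|\zeta|\le CKs_j$ and $|e_j|_\infty\le CKs_j$. The choice $\theta=0$ gives $u=a_j+\partial^*e_j$, and the choice $\phi=0$ gives $\zeta=\ell\int e_j\D\mu$.

It remains to bound $|e_j|_2$. Note that $e_0=0$. For $1\le i\le J$, the difference $d_i=e_i-e_{i-1}$ satisfies $|d_i|_\infty\le CKs_i$ and $|\partial^*d_i|_{(i)}=|a_{i-1}-a_i|_{(i)}\le CK$. Lemma~\ref{lem:shift}(c) gives $\ell_i|d_i|_1\le CK^2s_i$, and hence $\sqrt{\ell_i}\,|d_i|_2\le CK^{3/2}s_i$. By Lemma~\ref{lem:shift}(a),
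\[
\sqrt{\ell_j}\,|e_j|_2\le CK^{3/2}\sum_{i=1}^j2^{(j-i)/2}s_i\le CnK^{3/2}s_j.\qedhere
\]
\end{proof}

\subsection{Divergence-free corrections}
Let $\Xi$ and $\Xi^{j,i}$, $1\le i,j\le n$, be independent Poisson measures on $(0,1]\times S$ with intensity $\mathrm dt\otimes\mu$. We call them \emph{layers}. Let $R$ be the compound Poisson process formed by all their jumps, so that its L\'evy measure is $(1+n^2)\mu$. Let $Z=Z'+R$, where $Z'$ is any independent process. For an interval $I$ and a function $a$, put
\[
[a]_I(t)=\int_{(I\cap[0,t])\times S}a\D\Xi,\qquad a(I)=[a]_I(1),\qquad\tilde a(I)=a(I)-|I|\int a\D\mu.
\]
A superscript $j,i$ means that $\Xi$ is replaced by $\Xi^{j,i}$. For a path $V$, we write $V(I)$ for its increment over $I$.

A \emph{test functional} has the form $F(z)=\Phi(z_{t_1},\dots,z_{t_k})$, with $\Phi$ bounded and $\nabla\Phi$ bounded and continuous. Put $\nabla_VF=\sum_lV_{t_l}\partial_l\Phi$ and $|\nabla F|=\sum_l|\partial_l\Phi|$, so that $|\nabla_VF|\le V^*|\nabla F|$. The function $\phi_t(x)=\E[F(Z+x\1_{[t,1]})-F(Z)]$ belongs to $\mathcal C$. Mecke's formula~\cite[Thm~4.1]{LP} gives
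\begin{equation}\label{eq:mecke}
\E\nabla_{[a]_I}F(Z)=\int_I\int\phi_t'a\D\mu\D t,\qquad\E[\tilde a(I)F(Z)]=\int_I\int\phi_ta\D\mu\D t.
\end{equation}
The same identities hold conditionally on the other layers. Hence, if $a=\partial^*e$ and $G\in L^2(\p)$ is a function of the other layers, then
\begin{equation}\label{eq:ibp}
\E[G\,\nabla_{[e]_I}F(Z)]=\E[G\,\tilde a(I)F(Z)].
\end{equation}
This is true for each layer in place of $\Xi$.

The uncorrected velocity of the path is $V^0_t=bt+[u]_{(0,1]}(t)=\bar bt+\tilde u((0,t])$.

\begin{proposition}\label{prop:velocity}
There are a random path $V$ and a random variable $D$, with $\|V^*\|_p\le C\Lambda^6$ and $\|D\|_2\le C\Lambda^6\ve$, such that every test functional satisfies
\[
\E\nabla_{V^0}F(Z)=\E\nabla_VF(Z)+\E[DF(Z)].
\]
\end{proposition}

\begin{proof}
\underline{Step 1: unit translations.} Let $I\in\mathcal I_j$. If $s_j=0$, put $B_I=0$ and $D_I=0$. Otherwise, let $c$ be the shift from Lemma~\ref{lem:shift}(b) and $a=\partial^*c$. Put $\xi_i=1-c^{j,i}(I)=-\tilde c^{j,i}(I)$ and
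\[
B_I=\sum_{i=1}^n\xi_1\cdots\xi_{i-1}[c]^{j,i}_I,\qquad D_I=\sum_{i=1}^n\xi_1\cdots\xi_{i-1}\tilde a^{j,i}(I).
\]
We have $\ell_j|c|_2^2\le1/K$, so $\|\xi_i\|_p\le1/2$ by~\eqref{eq:bern} and the choice of $K$. The sum $B_I(1)$ telescopes to $1-\xi_1\cdots\xi_n$. By the independence of the layers,
\begin{equation}\label{eq:B}
\|B_I^*\|_p\le3,\qquad\|1-B_I(1)\|_p\le2^{-n},\qquad\|D_I\|_p\le C\Lambda/s_j.
\end{equation}
The variables $D_I$, $I\in\mathcal I_j$, are independent and centred. Applying~\eqref{eq:ibp} to each summand gives
\begin{equation}\label{eq:BD}
\E[G\,\nabla_{B_I}F(Z)]=\E[G\,D_IF(Z)]
\end{equation}
whenever $G$ has all moments and is a function of layers other than $\Xi^{j,1},\dots,\Xi^{j,n}$.

\underline{Step 2: the corrections.} For $1\le j\le J$ and $I\in\mathcal I_j$, define
\[
W_I=D_I[e_j-e_{j-1}]_I-\big(\tilde a_{j-1}(I)-\tilde a_j(I)\big)B_I+\sum_{I'}e_{j-1}(I')\big(D_IB_{I'}-D_{I'}B_I\big),
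\]
where $I'$ runs over the two halves of $I$. Since $\partial^*(e_j-e_{j-1})=a_{j-1}-a_j$, the identities~\eqref{eq:ibp} and~\eqref{eq:BD} show that the first two terms cancel in $\E\nabla_{W_I}F(Z)$. By~\eqref{eq:BD}, so do the two terms in each bracket of the sum. Thus
\begin{equation}\label{eq:null}
\E\nabla_{W_I}F(Z)=0.
\end{equation}
Note that $e_j=0$ and $a_j=u$ whenever $s_j=0$. In that case every coefficient of a path $B_I$ with $I\in\mathcal I_j$ vanishes.

By Proposition~\ref{prop:dec} and~\eqref{eq:bern}, for $I\in\mathcal I_j$ and $j\le J$,
\begin{equation}\label{eq:sizes}
\big\|\sup_t|\tilde a_j(I\cap[0,t])|\big\|_p\le C\Lambda^2,\qquad\|[e_j]_I^*\|_p\le C\Lambda^{7/2}s_j.
\end{equation}
The factors in each product in $W_I$ are independent, and $s_{j-1}\le s_j$. Hence $\|W_I^*\|_p\le C\Lambda^{9/2}$. The same bound holds for the $L^p$ norms of the coefficients of $B_I$ and $B_{I'}$.

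\underline{Step 3: increments.} Let $\bar B_I=B_I+(1-B_I(1))\1_{[\sup I,1]}$. This path is constant on either side of $I$, and its increment over $I$ is exactly $1$. Define $\bar W_I$ as $W_I$ with every $B$ replaced by $\bar B$. Put $\bar V^0=V^0$ and $\bar V^j=\bar V^{j-1}+\sum_{I\in\mathcal I_j}\bar W_I$. We claim that
\begin{equation}\label{eq:incr}
\bar V^j(I)=\bar b\ell_j+\tilde a_j(I)+D_Ie_j(I),\qquad I\in\mathcal I_j,\quad0\le j\le J.
\end{equation}
For $j=0$ this holds because $a_0=u$ and $e_0=0$. The induction step follows by adding
\[
\bar V^{j-1}(I)=\bar b\ell_j+\tilde a_{j-1}(I)+\sum_{I'}D_{I'}e_{j-1}(I')
\]
to
\[
\bar W_I(I)=D_Ie_j(I)-\tilde a_{j-1}(I)+\tilde a_j(I)-\sum_{I'}D_{I'}e_{j-1}(I').
\]
In particular, $\|\bar V^j(I)\|_p\le C\Lambda^{9/2}$ for $I\in\mathcal I_j$.

Let $O_j=\max_{I\in\mathcal I_j}\sup_{t\in I}|\bar V^j_t-\bar V^j_{\inf I}|$. Then $\|O_0\|_p\le C\Lambda^2$ and
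\begin{equation}\label{eq:osc}
O_j\le O_{j-1}+\max_{I'\in\mathcal I_{j-1}}|\bar V^{j-1}(I')|+\max_{I\in\mathcal I_j}\bar W_I^*.
\end{equation}
As $p\ge n$, taking a maximum of at most $2^n$ variables increases the $L^p$ norm by a factor of at most $2$. Hence $\|O_J\|_p\le C(1+n)\Lambda^{9/2}\le C\Lambda^6$.

\underline{Step 4: the top level.} If $J=n$, put $\bar V=\bar V^n$ and $D=0$, so that $\bar V^*=O_n$.

If $J<n$, then $s_{J+1}^{-2}<\ve^2\ell_{J+1}$. For $I\in\mathcal I_{J+1}$, put $\zeta_I=\bar V^J(I)$, $W_I=-\zeta_IB_I$ and $\bar W_I=-\zeta_I\bar B_I$. Set
\[
\bar V=\bar V^J+\sum_{I\in\mathcal I_{J+1}}\bar W_I,\qquad D=\sum_{I\in\mathcal I_{J+1}}\zeta_ID_I.
\]
The path $\bar V$ vanishes at the endpoints of the intervals in $\mathcal I_{J+1}$. One more use of~\eqref{eq:osc} gives $\|\bar V^*\|_p\le C\Lambda^6$. The variables $\zeta_I$ are independent of the layers $\Xi^{J+1,i}$. Thus~\eqref{eq:BD} gives $\sum_{I\in\mathcal I_{J+1}}\E\nabla_{W_I}F(Z)=-\E[DF(Z)]$, and
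\[
\E D^2=\sum_{I\in\mathcal I_{J+1}}\E\zeta_I^2\,\E D_I^2\le C\Lambda^{11}\ell_{J+1}^{-1}s_{J+1}^{-2}\le C\Lambda^{11}\ve^2.
\]

In both cases, let $V$ be $V^0$ plus the sum of all the $W_I$. The required identity follows from~\eqref{eq:null} and the previous paragraph. Finally, $V-\bar V$ is a sum of at most $C2^n$ step functions. The height of each is a coefficient of $L^p$ norm at most $C\Lambda^{9/2}$, times an independent factor $1-B_I(1)$. By~\eqref{eq:B}, $\|(V-\bar V)^*\|_p\le C\Lambda^{9/2}$.
\end{proof}

\subsection{From velocities to couplings}

\begin{proposition}\label{prop:smoothed}
We have $\hat X+R\sim_{C\Lambda^6}\hat Y+R$.
\end{proposition}

\begin{proof}
Let $Z^\tau=\hat X^{(1-\tau)}+\hat Y^{(\tau)}+R$ for $\tau\in[0,1]$. Its drift and its finite L\'evy measure are affine in $\tau$, with derivatives $b$ and $\eta$. Let $F$ be a test functional with $|F|\le1$ and $|\nabla F|\le1$. The perturbation formula for Poisson measures~\cite[Ch.~19]{LP} reads
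\[
\frac{\mathrm d}{\mathrm d\tau}\E F(Z^\tau)=\E\nabla_{(bt)_{t\le1}}F(Z^\tau)+\int_0^1\int\phi_t\D\eta\D t,
\]
with $\phi_t$ defined from $Z=Z^\tau$. By~\eqref{eq:flux} and~\eqref{eq:mecke}, the right-hand side equals
\[
\E\nabla_{V^0}F(Z^\tau)+\E[\tilde\alpha((0,1])F(Z^\tau)]+O(\ve)=\E\nabla_{V^0}F(Z^\tau)+O(\ve).
\]
Apply Proposition~\ref{prop:velocity}. By the inequalities of H\"older and Markov, the expectation of $V^*$ on the event $\{V^*>e\|V^*\|_p\}$ is at most $e^{1-p}\|V^*\|_p\le\ve\|V^*\|_p$. Hence, for some $H\le C\Lambda^6$,
\begin{equation}\label{eq:speed}
\Big|\frac{\mathrm d}{\mathrm d\tau}\E F(Z^\tau)\Big|\le H\,\E|\nabla F(Z^\tau)|+H\ve.
\end{equation}

Fix times $t_1,\dots,t_k$, identify a path with its values at these times, and give $\R^k$ the maximum norm. Let $E\subset\R^k$ be closed and non-empty. By mollification, choose a smooth $1$-Lipschitz function $d$ within $1$ of $\operatorname{dist}(\cdot,E)$. Let $\varphi$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[3,\infty)$, with $|\varphi'|\le1$. The functionals $F_\tau=\varphi(d-H\tau)$ satisfy $\partial_\tau F_\tau\ge H|\nabla F_\tau|$. By~\eqref{eq:speed}, the derivative of $\tau\mapsto\E F_\tau(Z^\tau)$ is at least $-H\ve$. Therefore
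\[
\p(Z^0\in E)\le\p\big(\operatorname{dist}(Z^1,E)\le H+4\big)+H\ve.
\]
By Strassen's theorem~\cite{Str}, $Z^0$ and $Z^1$ can be coupled so that $\max_l|Z^0_{t_l}-Z^1_{t_l}|>H+4$ has probability at most $H\ve$.

Take such couplings along the dyadic grids. Their laws are tight on the product of two Skorokhod spaces. Since L\'evy processes have no fixed discontinuities, any limit point satisfies the same bound on every dyadic grid. By right-continuity, it satisfies the bound on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $h\in(0,1]$, the pair $(X^{(h)},Y^{(h)})$ satisfies Assumption (W) with the same $A$ and $\ve$, and with $hN$ in place of $N$. Apply Lemma~\ref{lem:fill}, with $k=1+n^2$, and Proposition~\ref{prop:smoothed} to this pair. For some $L\le C\Lambda^2$ that does not depend on $h$, we obtain
\begin{equation}\label{eq:step}
X^{(h)}+(X+Y)^{(Lh)}\sim_{C\Lambda^6}Y^{(h)}+(X+Y)^{(Lh)}.
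\end{equation}
Let $U^a=X^{(1-a)}+Y^{(a)}$. If $a\le1/2$ and $h\le a/(L+1)$, add $X^{(1-a-h-Lh)}+Y^{(a-Lh)}$ to both sides of~\eqref{eq:step}. This gives $U^a\sim_{C\Lambda^6}U^{a+h}$. Starting from $a_0=\ve/(2+2N)$, we reach $1/2$ in at most $C(L+1)\log(1/a_0)\le C\Lambda^3$ such steps. Hence $U^{a_0}\sim_{C\Lambda^9}U^{1/2}$.

It remains to compare $X=U^0$ with $U^{a_0}$, and for this it suffices to compare independent copies of $X^{(a_0)}$ and $Y^{(a_0)}$. With probability at least $1-\ve$, neither has a jump larger than $1$ in modulus. The difference of their small-jump and Gaussian parts is a martingale of variance at most $a_0N\le\ve$, so it stays in $[-1,1]$ with probability at least $1-\ve$. Assumption (W) with $\theta=1$ and $f=0$ gives $|b|\le C(1+N)$, so $a_0|b|\le C$. Thus $X\sim_CU^{a_0}$, and $X\sim_{C\Lambda^9}U^{1/2}$. By symmetry, $Y\sim_{C\Lambda^9}U^{1/2}$.
\end{proof}

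\section{Lower bounds}\label{sec:lower}

\begin{proposition}\label{prop:lower}
There is an absolute $c>0$ such that $\Pi_1(X,Y;c)<c\ve/\sqrt{\log(e/\ve)}$ implies $\F(1,1,\ve)$.
\end{proposition}

\begin{proof}
Take a coupling under which $E=\{\sup_{t\le1}|X_t-Y_t|\le c\}$ satisfies $\delta=\p(E^{\mathsf c})<c\ve/\sqrt{\log(e/\ve)}$, where $c\le1/2$. Fix $|\theta|\le1$ and $f\in\mathcal F_1$, and omit them from the notation. Split $(0,1]$ into $k=\lceil8(Q+\Psi)\rceil\le9(Q+\Psi)$ equal intervals $I$, and put
\[
\Sigma_X=\sum_I\exp\Big(i\theta X(I)+i\sum_{s\in I}f(\Delta X_s)\Big).
\]
Define $\Sigma_Y$ in the same way. Since $|e^z-1|\ge|z|(1-|z|)$ for $|z|\le1$,
\[
|\E\Sigma_X-\E\Sigma_Y|=k\,|e^{\psi_X/k}|\,|1-e^{(\psi_Y-\psi_X)/k}|\ge\tfrac78e^{-1/8}\Psi\ge\tfrac34\Psi.
\]

On $E$, simultaneous jumps differ by at most $1$. If $\Delta X_s<z<\Delta Y_s$, then $\Delta X_s\in(z-1,z)$ and $\Delta Y_s\in(z,z+1)$, and symmetrically with the processes exchanged. So for $|z|>1$, the number of times at which $z$ lies strictly between the two jumps has expectation at most $\kappa_1(z)$ on $E$. It follows that
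\[
\E[|\Sigma_X-\Sigma_Y|\1_E]\le2c|\theta|k+\int|f'|\kappa_1\D z.
\]

The sum $\Sigma_X$ has $k$ independent terms of modulus $1$. Hoeffding's inequality gives
\[
\E[|\Sigma_X-\E\Sigma_X|\1_{E^{\mathsf c}}]\le C\delta\sqrt{k\log(e/\delta)}\le c'\ve\sqrt k,
\]
where $c'\to0$ as $c\to0$. The same holds for $\Sigma_Y$. Now use the identity
\[
\p(E)(\E\Sigma_X-\E\Sigma_Y)=\E[(\Sigma_X-\Sigma_Y)\1_E]+\E[(\Sigma_X-\E\Sigma_X)\1_{E^{\mathsf c}}]-\E[(\Sigma_Y-\E\Sigma_Y)\1_{E^{\mathsf c}}]
\]
and the inequality $\sqrt{Q+\Psi}\le\sqrt Q+\Psi$. They give
\[
\tfrac34(1-c)\Psi\le18c|\theta|Q+\int|f'|\kappa_1\D z+6c'\ve\sqrt Q+(18c+6c')\Psi.
\]
For small $c$, this implies~\eqref{eq:F}.
\end{proof}

\section{Proofs of the results in Section~\ref{sec:main}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale to $T=r=1$. Assumption $\F(1,1,\ve)$ implies Assumption (W) with $A=2$, so (a) follows from Theorem~\ref{thm:upper}. Part (b) is Proposition~\ref{prop:lower}.
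\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
\underline{Part (a).} If $a$ is attainable at $\infty$ and $a'>a$, then $\Pi_T(X,Y;cT^{a'})\to0$ as $T\to\infty$. By Theorem~\ref{thm:main}(b), $\F(T,T^{a'},1)$ holds for all large $T$.

Conversely, suppose that $\F(T,T^a,1)$ holds for all large $T$, and fix a small $\delta>0$. Using it at time $T^{1+\delta}$, together with~\eqref{eq:horizon}, gives $\F(T,T^{a(1+\delta)},T^{-\delta/2})$. Here $\Lambda=O(\log T)$, so for large $T$ we have
\[
\Pi_T(X,Y;T^{a(1+2\delta)})\le T^{-\delta/4}.
\]
Use such couplings independently for the increments on the intervals $[2^k,2^{k+1}]$. By the Borel--Cantelli lemma, $a(1+2\delta)$ is attainable.

The argument at $0$ is the same. In the first half, take $a'<a$. In the second, use the time $T^{1-\delta}$ to get $\Pi_T(X,Y;T^{a(1-2\delta)})\le T^{\delta/4}$ for small $T$, and couple the increments on the intervals $[2^{-k-1},2^{-k}]$.

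\underline{Part (b).} For $r\in(r_*,1]$, apply Theorem~\ref{thm:main}(a) with $\ve=r$ and $N_1(r)\le N_1(1)/r^2$. For $r<r_*$, apply Theorem~\ref{thm:main}(b) with $\ve=r$. Let $r\to r_*$. If $r_*=1$, the upper bound is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walks}]
Let $X^M,Y^M$ be the unit-rate compound Poisson processes whose jumps are the steps of the two walks increased by $M$.

The inequality~\eqref{eq:F} for the walks implies $\F(T,r,\ve)$ for $(X^M,Y^M)$, whose activity is at most $2T$. Theorem~\ref{thm:main}(a) couples these processes within $r'=C\Lambda^9r$, outside an event of probability $C\Lambda^9\ve$. Take $M$ so large that, with probability at least $1-\ve$, all their jumps up to time $T$ exceed $2r'$. Outside the exceptional events, the processes then jump at the same times. The underlying walks therefore stay within $r'$ for a Poisson number of steps, which is at least $T/2$ except with probability $e^{-cT}$. Concatenating two independent copies of the coupling of the first $\lceil T/2\rceil$ steps proves (a).

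For (b), suppose that the walks can be coupled for $T$ steps within $c'r$, with failure probability less than $c'\ve/\sqrt{\log(e/\ve)}$. Concatenate two independent copies of this coupling and run both walks with a common Poisson clock. The clock exceeds $2T$ at time $T$ with probability at most $e^{-cT}$. If $c'$ is small and $T$ is large, Theorem~\ref{thm:main}(b) gives $\F(T,r,\ve)$ for $(X^M,Y^M)$ and every $M$. For compactly supported $f$, take a large $M$ with $\theta M\in2\pi\mathbb Z$ and use $f(\cdot-M)\in\mathcal F_r$. This gives~\eqref{eq:F} for the walks. Since $\kappa_r$ is integrable, the inequality extends to all Lipschitz $f$ by dominated convergence.

The almost sure statement follows as in Corollary~\ref{cor:rates}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimodal}]
Rescale to $T=r=1$. For $f\in\mathcal F_2$, put $\mathcal E=\int|f'|\bar\kappa_2\D z$. We show that, for $|\theta|\le1/2$,
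\begin{equation}\label{eq:goal}
\Psi(\theta,f)\le C\big(\omega_\theta(Q(\theta,f))+\mathcal E\big).
\end{equation}
This is Assumption (W) for $(X/2,Y/2)$, so Theorem~\ref{thm:upper} then gives the conclusion of Theorem~\ref{thm:main}(a). The proof of Corollary~\ref{cor:rates} is unchanged, because~\eqref{eq:horizon} holds for each $(\theta,f)$ separately.

The case $\theta=0$ of~\eqref{eq:goal} is assumed, so let $L=1/|\theta|\in[2,\infty)$. Write $\varrho$ for the density of $\nu_Y$, and put $w=e^{if}-1$, $h(x)=\theta x+f(x)$ and $Q=Q(\theta,f)$. We claim that
\begin{equation}\label{eq:hardy}
U:=\int|w|(\varrho+\kappa_1)\D x\le C(Q+L\mathcal E).
\end{equation}
By symmetry, it suffices to integrate over $(2,\infty)$. We have $\kappa_1(x)\le\min\{\nu_Y(x-1,x+1),\nu(x,x+1)\}$. For $x\ge z>2$, the monotonicity of $\varrho$ therefore gives
\[
\nu_Y(z,z+1)\le\bar\kappa_2(z),\qquad\kappa_1(x)\le\bar\kappa_2(z).
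\]
(For the second bound, treat $x\le z+1$ and $x>z+1$ separately.) Hence $\int_z^{4L}(\varrho+\kappa_1)\le8L\bar\kappa_2(z)$. As $|w(x)|\le\int_2^x|f'|$, the interval $(2,4L)$ contributes at most $8L\mathcal E$ to $U$. The half-line $[4L,\infty)$ contributes at most $6\nu_Y(3L,\infty)$.

Let $I_k=[kL,(k+1)L]$ for $k\ge1$. Either $\int_{I_k}|f'|>1/10$, or $h$ is at distance at least $1/5$ from $2\pi\mathbb Z$ on a subset of $I_k$ of measure at least $2L/5$. In both cases,
\[
L\le C\int_{I_k}(1-\cos h+L|f'|)\D x.
\]
Multiply by $\varrho((k+2)L)$, which is at most $\min\{\varrho,\bar\kappa_2\}$ on $I_k$, and sum over $k$. This gives $\nu_Y(3L,\infty)\le C(Q+L\mathcal E)$ and proves~\eqref{eq:hardy}.

Next, let $\phi$ be a complex Lipschitz function that vanishes on $[-1,1]$ and satisfies $|\phi|\le4$. Applying~\eqref{eq:F} with $\theta=0$ to $\arcsin(\Re\phi/8)$ and $\arcsin(\Im\phi/8)$ gives
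\begin{equation}\label{eq:J}
\Big|\int\phi\D(\nu_X-\nu_Y)\Big|\le C\int|\phi'|\kappa_1\D z+C\ve\Big(1+\int|\phi|^2\D\nu\Big)^{1/2}.
\end{equation}
The choice $\phi=|w|^2$ shows that $G=\int|w|^2\D\nu$ satisfies $G\le4U+C\mathcal E+C\sqrt{1+G}$. By~\eqref{eq:hardy}, $G\le C(Q+L\mathcal E)$. Also $Q(\theta,0)\le2Q+G$. Finally, $\psi_X(\theta,f)-\psi_X(\theta,0)=\int e^{i\theta x}w\D\nu_X$, and likewise for $Y$. Applying~\eqref{eq:J} to $\phi=e^{i\theta x}w$, and~\eqref{eq:F} with $f=0$, we obtain
\[
\Psi(\theta,f)\le2\omega_\theta(2Q+G)+C\big(\mathcal E+|\theta|U+\omega_\theta(1+G)\big).
\]
The bounds on $U$ and $G$ give~\eqref{eq:goal}.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have shown that an explicit Fourier inequality determines how closely two real L\'evy processes, or two real random walks, can be coupled. The following questions are not answered here.

\begin{itemize}
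\item \emph{Higher dimensions.} The upper bound is proved only on the real line. Lemma~\ref{lem:shift} uses the order of $\R$ and a single scale $s_j$ at each level, whereas in $\R^d$ this scale depends on the direction.
\item \emph{The logarithmic factor.} We do not expect the power $9$ to be optimal. By Remark~\ref{rem:log}, it cannot be replaced by a power smaller than $1$.
\item \emph{Wasserstein distances.} By Markov's inequality, Theorem~\ref{thm:main}(b) bounds from below every $L^q$-Wasserstein distance considered in~\cite{GKM}. Part (a) gives upper bounds for bounded costs and, by H\"older's inequality, under higher moment assumptions. We do not obtain a two-sided formula for a fixed $q$, since that distance also depends on the size of the error on the exceptional event.
\item \emph{Simulation.} Our coupling is not required to be adapted, and it is obtained through the theorems of Hahn--Banach and Strassen. A version that can be sampled efficiently would be of interest for multilevel Monte Carlo methods.
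\end{itemize}

\end{document}
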